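\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{slide}{Sliding Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sM}{{\mathscr M}}
\newcommand{\sU}{{\mathscr U}}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\bd}{\partial}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\bit}{\it\bfseries}
\newcommand{\vs}{\vspace{6pt}}

\begin{document}

\title{Paths in polynomial connectedness loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

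\begin{abstract}
We prove that in every degree a single path component of the connectedness locus contains all hyperbolic components and all combinatorially rigid polynomials whose cycles are repelling. We also prove that the support of the bifurcation measure is connected.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns paths in the connectedness locus $\sC(d)$ of monic centered polynomials of degree $d\geq 2$. The locus is compact and connected by the work of Douady and Hubbard \cite{DH1}, Branner and Hubbard \cite{BH}, and Lavaurs \cite{La}. Lavaurs also found that $\sC(3)$ is not locally connected, and Milnor then observed that computer pictures ``suggest that the cubic connectedness locus may not even be path-wise connected'' \cite{M1}. In real slices this suspicion is justified. Hubbard and Schleicher proved that the multicorns are not path connected \cite{HS}, and Inou and Mukherjee showed that the ``umbilical cords'' leading to certain hyperbolic components of real cubics oscillate instead of landing \cite{IM}. \vs

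These pathologies occur at parabolic basins that attract two critical orbits. The same configuration produces the wild Hausdorff limits of external rays described by Petersen and Zakeri \cite{PZ1}. They show that the landing point of a periodic ray can jump under a limit in $\sC(d)$, but only across a parabolic basin containing at least two critical points of the return map (see also \cite{PZ2,W2} for the role of multipliers and \cite{PZ3} for an application to limbs). This suggests looking for paths along which only one critical point is free at any given time. We show that such paths reach every hyperbolic component. \vs

\noindent
{\bf Convention.} A polynomial is called {\bit repelling} if all its cycles in $\CC$ are repelling. \vs

The rational lamination $\lambda(P)$ of $P\in\sC(d)$ is the equivalence relation on $\QQ/\ZZ$ which records the external rays that land together. The polynomials in $\sC(d)$ with the same rational lamination as $P$ form its {\bit class}, and $P$ is {\bit rigid} if it is alone in its class.

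\begin{thmx}[Paths to rigid polynomials]\label{A}
Every rigid repelling polynomial in $\sC(d)$ can be joined to $z\mapsto z^d$ by a path in $\sC(d)$.
\end{thmx}

By the rigidity theorem of Kozlovski and van Strien \cite{KS}, this applies to every repelling polynomial in $\sC(d)$ that is at most finitely renormalizable. In particular it applies to the {\bit Misiurewicz} polynomials, those whose critical points are all strictly preperiodic.

\begin{thmx}[Paths to hyperbolic components]\label{B}
Every hyperbolic polynomial in $\sC(d)$ can be joined to $z\mapsto z^d$ by a path in $\sC(d)$.
\end{thmx}

Thus every oscillating umbilical cord of a real slice can be bypassed in the complex locus. \vs

Let $\Sigma(d)$ be the support of the bifurcation measure. Dujardin and Favre showed that it is the Shilov boundary of $\sC(d)$ and the closure of the set of Misiurewicz polynomials \cite{DF}. For $d=2$ it is the boundary of the Mandelbrot set $\sM$. For $d\geq3$ it is smaller than $\bd\sC(d)$, and its connectivity does not follow from that of $\sC(d)$.

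\begin{thmx}[Connectivity of the Shilov boundary]\label{C}
The set $\Sigma(d)$ is connected. The path component of $z\mapsto z^d$ in $\sC(d)$ contains a dense subset of $\Sigma(d)$ of full bifurcation measure.
\end{thmx}

For $d=2$, arcs to all Misiurewicz parameters and hyperbolic components were constructed by Kahn and by Riedl \cite{R,S1}. We use their theorem, and we follow Kahn's idea of relying on Yoccoz-type rigidity outside the small copies of $\sM$ while crossing the copies separately. For $d\geq 3$ the closest results we know concern one-dimensional slices with a periodic critical point \cite{Ro,W1}. \vs

We do not settle Milnor's question in full. For $d=2$ it would amount to the path connectivity of $\sM$. The theorems above leave out non-rigid infinitely renormalizable polynomials, polynomials with an indifferent cycle, and non-hyperbolic polynomials with an attracting cycle. What they show is that no counterexample can be found among hyperbolic or typical polynomials. \vs

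The main reduction is phrased in terms of critical portraits. A {\bit generic portrait} is a collection of $d-1$ disjoint closed chords of the unit disk, each joining two angles with the same image under $t\mapsto dt \pmod \ZZ$. This image is the {\bit value} of the chord. By the period of a rational angle we mean the period of the cycle on which its orbit ends. A {\bit slide} is a path $\Theta(t)$, $a\leq t\leq b$, of generic portraits in which one chord has value $t$ and the other $d-2$ chords are fixed, such that
\begin{enumerate}[leftmargin=*]
\item[$\bullet$] $a$, $b$ and the fixed values are strictly preperiodic;
\item[$\bullet$] the fixed values have pairwise distinct periods, and $[a,b]$ avoids the cycles on which their orbits end.
\end{enumerate}
Kiwi associates to every portrait $\Theta$ an impression $I(\Theta)\subset\sC(d)$, which is a single Misiurewicz polynomial $P_\Theta$ when $\Theta$ is strictly preperiodic (\S\ref{port}). Let $\hat I(\Theta)$ be the union of $I(\Theta)$ and the classes of its repelling members.

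\begin{slide}
For every slide, $P_{\Theta(a)}$ and $P_{\Theta(b)}$ can be joined
\begin{enumerate}
\item[(i)] by a continuum in $\Sigma(d)$ contained in $\bigcup_t I(\Theta(t))$;
\item[(ii)] for every $\eta>0$, by a path in $\sC(d)$ contained in the $\eta$-neighborhood of $\bigcup_t \hat I(\Theta(t))$.
\end{enumerate}
\end{slide}

The proof has three steps. \vs

$\bullet$ Classes of repelling polynomials are upper semicontinuous. The point is that wild limits of rays can affect only finitely many cycles, which is too few to change the lamination (\S\ref{lam}). \vs

$\bullet$ A slide is realized by a sector of parameter rays in an algebraic curve with one free critical point. The impressions of these rays are points, except possibly at infinitely renormalizable parameters (\S\ref{sector}, \S\ref{imp}). \vs

$\bullet$ The exceptional angles are covered by intervals that can be bridged by lifts of arcs in $\sM$, and the bridges can be chosen to shrink (\S\ref{bridge}, \S\ref{pfslide}). \vs

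Theorems \ref{A} and \ref{C} are deduced in \S\ref{pfAC}, and Theorem \ref{B} in \S\ref{pfB}.

\section{Background material}

We use the following notation:
\begin{enumerate}[leftmargin=*]
\item[$\bullet$] $K_P$, $J_P$, $G_P$: the filled Julia set, Julia set and Green's function of $P$
\item[$\bullet$] $R_{P,\theta}$: the external ray at angle $\theta\in\RR/\ZZ$; its point at potential $r$ is $R_{P,\theta}(r)$
\item[$\bullet$] $m_d$: the map $t\mapsto dt$ on $\RR/\ZZ$
\end{enumerate}
We freely use the classical fact that every non-repelling cycle which is not superattracting requires its own critical point with infinite bounded orbit, and that a parabolic cycle requires one for each cycle of petals.

\subsection{Rays and laminations}\label{rays}

A rational ray of $P$ is {\bit stable} if it and its forward images are unbroken, and the orbit of its landing point ends on a repelling cycle without meeting a critical point. The closure of a stable ray moves holomorphically under all small perturbations of $P$. Two stable rays land together after such a perturbation if and only if they do so for $P$ \cite{DH1,GM}. Pulling back gives the following.

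\begin{lemma}\label{land}
Let $P_n\to P$ in $\sC(d)$ and let $\theta$ be rational. If the orbit of the landing point of $R_{P,\theta}$ ends on a repelling cycle, then the landing points of $R_{P_n,\theta}$ converge to it.
\end{lemma}

When the cycle is parabolic the conclusion can fail; this is the wild case of \cite{PZ1}. \vs

For every $P\in\sC(d)$ the relation $\lambda(P)$ is closed in $\QQ/\ZZ\times\QQ/\ZZ$, and its equivalence classes are finite and pairwise unlinked \cite{K1}. All periodic rays landing on a given cycle have the same period. \vs

Suppose $P\in\sC(d)$ is repelling. By \cite{K2}, the closure of $\lambda(P)$ generates an equivalence relation on $\RR/\ZZ$ with finite unlinked classes. The quotient $D$ is a dendrite and a monotone factor of $J_P$. The map $f:D\to D$ induced by $m_d$ is finite-to-one, and locally injective away from finitely many points. The equivalence classes of $\lambda(P)$ are the {\bit rational points} of $D$. Every arc of $D$ contains a rational point, and the preimage in $J_P$ of a rational point is a single point.

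\begin{theorem}[\cite{KS}, together with \cite{K2}]\label{rigid}
A repelling polynomial in $\sC(d)$ which is at most finitely renormalizable is rigid.
\end{theorem}

\subsection{Critical portraits}\label{port}

A {\bit critical portrait} is a collection $\Theta=\{\Theta_j\}$ of disjoint unlinked finite subsets of $\RR/\ZZ$, each with at least two elements and mapped to one point by $m_d$, such that $\sum(\#\Theta_j-1)=d-1$. Consider a polynomial all of whose critical points escape. It is {\bit visible} with portrait $\Theta$ if, for each $j$, the rays with angles in $\Theta_j$ run from $\infty$ until they first crash, all at one critical point, and these account for all critical points. The impression $I(\Theta)$ is the set of limits in $\sC(d)$ of visible polynomials whose portraits tend to $\Theta$.

\begin{theorem}[Kiwi \cite{K3}; see also \cite{BFH}]\label{kiwi}
The impression $I(\Theta)$ is non-empty, compact and upper semicontinuous in $\Theta$. Moreover:
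\begin{enumerate}
\item[(i)] Either every member of $I(\Theta)$ has a non-repelling cycle, or all members are repelling and have the same rational lamination, which identifies the angles of each rational $\Theta_j$. The first alternative holds if $\Theta$ contains a periodic angle.
\item[(ii)] If all angles of $\Theta$ are strictly preperiodic, then $I(\Theta)=\{P_\Theta\}$, where $P_\Theta$ is the unique Misiurewicz polynomial for which the rays of each $\Theta_j$ land together at a critical point.
\item[(iii)] Every repelling polynomial in $\sC(d)$ has the same rational lamination as the members of some impression.
\end{enumerate}
\end{theorem}

With the lifted values as coordinates, each connected component of the set of generic portraits is a convex polytope invariant under rotation of the circle. Every portrait lies in the closure of such a polytope: split each $\Theta_j$ into chords and displace them slightly. The closure of each polytope contains a portrait of the form $\{\theta+k/d:0\leq k<d\}$. To see this, rotate one chord until it touches another, merge the two, rotate the merged set, and so on. By rotation invariance the closure contains all portraits of this form. Fix a strictly preperiodic one and call it $\Theta^*$. Convexity now gives:

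\begin{lemma}\label{hub}
For every portrait $\Theta$ there is a path of generic portraits, parametrized by $]0,1[$, which tends to $\Theta$ at one end and to $\Theta^*$ at the other.
\end{lemma}

\subsection{Quadratic puzzles}\label{puz}

Let $\Gamma$ be a finite forward invariant union of closed stable rays of $P$. The puzzle pieces of depth $n$ are the components of $P^{-n}(\{G_P<1\}\sm\Gamma)$. Let $c$ be a simple critical point and $v=P(c)$. A {\bit quadratic puzzle} for $c$ consists of an integer $p\geq1$ and puzzle pieces $A'\subset A$ containing $v$ such that
\begin{enumerate}[leftmargin=*]
\item[$\bullet$] $P^{\circ p}:A'\to A$ is proper of degree $2$ and $c\in P^{\circ (p-1)}(A')$;
\item[$\bullet$] the pieces $A',P(A'),\ldots,P^{\circ (p-1)}(A')$ are bounded by stable rays and equipotentials, and their closures contain no other critical point.
\end{enumerate}
The puzzle persists under perturbation, with the same angles. We call the finite list of these angles its {\bit type}. We need three standard facts. \vs

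(Q1) A slight thickening of the pieces, which can be done analytically in the parameter locally, makes $P^{\circ p}$ quadratic-like with critical value $v$. Its filled Julia set consists of the points whose $P^{\circ p}$-orbit stays in $\ov{A'}$ \cite{M2,IK}. \vs

(Q2) Let $T$ be the compact set of angles whose rays, at low potential, stay in $\ov{A'}$ under $P^{\circ p}$. There is a continuous order-preserving surjection $\pi:T\to\RR/\ZZ$ which semiconjugates $m_d^{\circ p}$ to $m_2$. Both $T$ and $\pi$ depend only on the type. An irrational angle has one preimage under $\pi$, and a rational angle has only rational preimages. Suppose the small Julia set is connected and $t\in T$ is rational. Then $R_{P,t}$ lands at the point which corresponds, under straightening, to the landing point of the ray at angle $\pi(t)$ \cite{DH2,LP,IK}. In particular, each irrational point of $T$ is approached from both sides by irrational points of $T$, and also by points with strictly preperiodic $\pi$-image. \vs

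(Q3) Suppose the puzzle persists over a connected Riemann surface $W$. Let $B\subset W$ be the closed set where the small Julia set is connected. The straightening map $\chi:B\to\sM$ is continuous. Unless $B=W$ and $\chi$ is constant, it is locally the restriction of a finite branched covering to the preimage of $\sM$ \cite{DH2}. In that case a path in $\sM$ can be lifted from any point of $B$ over its initial point, either to the end or until the lift leaves a prescribed compact subset of $W$.

\subsection{Arcs in the Mandelbrot set}\label{man}

\begin{theorem}[Kahn, Riedl \cite{R,S1}]\label{veins}
Every Misiurewicz parameter, and every point in the closure of a hyperbolic component, can be joined to $0$ by an arc in $\sM$.
\end{theorem}

A continuum of infinitely renormalizable parameters lies in a single fiber of $\sM$, and all points of that fiber are infinitely renormalizable. The fiber is the intersection of nested closed neighborhoods in $\sM$, each cut off from the rest of $\sM$ by finitely many cut points \cite{S2}. An arc in $\sM$ with both ends in one of these neighborhoods cannot leave it.

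\section{Limits of laminations}\label{lam}

\begin{lemma}\label{many}
Let $P\in\sC(d)$ be repelling. Every arc of its dendrite $D$ contains rational points from infinitely many grand orbits.
\end{lemma}

\begin{proof}
Suppose this fails for an arc, and let $Y$ be the union of the forward images of that arc. Periodic points of $f$ are rational, so $Y$ contains only finitely many of them. Each has finitely many branches. Hence the germs of arcs in $Y$ issuing from periodic points form a finite set.

Each such germ $g$ is fixed by an iterate of $f$. This iterate pushes the points of $g$ away from the base point, because $m_d$ is expanding. So we can represent $g$ by a short arc $\alpha_g\subset Y$ such that every initial segment of $\alpha_g$ contains an initial segment which some iterate of $f$ maps homeomorphically onto $\alpha_g$.

Choose a rational point in the interior of $\alpha_g$. A short subarc issuing from it is mapped homeomorphically by an iterate of $f$ onto some $\alpha_{g'}$. Repeat this with $g'$, and continue until a germ recurs. We obtain a germ $g$ and a subarc of $\alpha_g$, away from the base point, which an iterate maps homeomorphically onto $\alpha_g$. Together with a short initial segment of $\alpha_g$, this subarc forms a horseshoe. Hence $\alpha_g\subset Y$ contains infinitely many periodic points, a contradiction.
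\end{proof}

\begin{theorem}[Semicontinuity of classes]\label{usc}
Suppose $P_n\to P$ and $Q_n\to Q$ in $\sC(d)$, with $\lambda(P_n)=\lambda(Q_n)$ for all $n$. If $P$ is repelling, then $Q$ is repelling and $\lambda(Q)=\lambda(P)$.
\end{theorem}

\begin{proof}
Call a rational point of the dendrite of $P$ {\it allowed} if its grand orbit contains no critical point of $P$, and no angle whose ray for $Q$ lands at a parabolic point. This excludes only finitely many grand orbits. By Lemma \ref{many}, every arc contains allowed points.

The rays of an allowed point are stable for $P$. So they land together for $P_n$, and therefore for $Q_n$, when $n$ is large. By Lemma \ref{land} they land together for $Q$.

Let $\theta,\theta'$ be consecutive angles of an arbitrary rational point $y$. They bound a branch of $D$ at $y$. Take allowed points converging to $y$ along an arc in this branch. Their edges facing $y$ converge to the chord $\theta\theta'$. Since $\lambda(Q)$ is closed, it identifies $\theta$ and $\theta'$. Thus $\lambda(P)\subset\lambda(Q)$.

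Suppose $\lambda(Q)$ identified two angles belonging to different points of $D$. The arc between these points contains infinitely many rational points, each linked with that pair of angles. All of them would lie in a single equivalence class of $\lambda(Q)$, which is finite. So $\lambda(Q)=\lambda(P)$.

Finally, $P^{\circ k}$ has $d^k$ distinct fixed points, and each receives a periodic ray. Since the laminations agree, $Q^{\circ k}$ also has $d^k$ distinct fixed points that receive periodic rays. So every cycle of $Q$ is repelling or parabolic, and no iterate of $Q$ has a multiple fixed point. Hence $Q$ is repelling.
\end{proof}

Combining this with the semicontinuity of impressions, we obtain:

\begin{corollary}\label{shrink}
Suppose $I(\Theta)=\{P\}$, where $P$ is repelling and rigid. Then $\hat I(\Theta_n)\to\{P\}$ whenever $\Theta_n\to\Theta$.
\end{corollary}

\begin{lemma}\label{expuz}
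Let $P\in\sC(d)$ be repelling and infinitely renormalizable. Suppose all its critical points are preperiodic except for one simple critical point $c$. Then $c$ has a quadratic puzzle with connected small Julia set, and $\Gamma$ can be chosen disjoint from the grand orbits of the critical points.
\end{lemma}

\begin{proof}
A given cycle avoids the small Julia sets of all renormalizations of sufficiently large period \cite{Mc,I}. So $c$ lies in a cycle of small Julia sets containing no preperiodic critical point. In particular, these critical points are not in the closure of the orbit of $c$.

By Lemma \ref{many} and \S\ref{rays}, each preperiodic critical point has arbitrarily small neighborhoods in $K_P$ cut out by rational rays landing outside the critical grand orbits. Choose such neighborhoods disjoint from the orbit of $c$. Let $\Gamma$ be the union of the forward images of their bounding rays. Then a piece which meets the orbit of $c$ has no preperiodic critical point in its closure.

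The small Julia sets of a sufficiently deep renormalization avoid $\Gamma$, so each lies in a single piece of every depth. Hence the nest of pieces around $P(c)$ is periodic. Let $p$ be its minimal period. At large depth only one of the $p$ pieces in the cycle contains $c$, and we obtain a quadratic puzzle.
\end{proof}

\section{Proof of the Sliding Lemma}

Fix a slide. Let $\Theta_1(t)$ be the moving chord, and let $\Theta_2,\ldots,\Theta_{d-1}$ be the fixed chords, with values $\theta_2,\ldots,\theta_{d-1}$. The forward orbits of the $\theta_j$ meet $[a,b]$ in finitely many angles, all strictly preperiodic. Let $J$ be one of the open intervals into which these angles cut $]a,b[$. It suffices to prove the Lemma with $\ov J$ in place of $[a,b]$.

\subsection{A sector of parameter rays}\label{sector}

Choose a strictly preperiodic $\tau\in J$ whose period differs from those of the $\theta_j$. For $P_{\Theta(\tau)}$, the chords land at critical points $c_1,\ldots,c_{d-1}$ whose orbits end on different cycles. So these critical points are simple, and the orbit of one contains no other. Write $v_j$ for the critical value of $c_j$.

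In the space of polynomials with marked critical points, let $V$ be the algebraic set where $c_2,\ldots,c_{d-1}$ satisfy the same preperiodicity relations as they do for $P_{\Theta(\tau)}$. We call these critical points {\bit passive}. Every component of $V$ has positive dimension, so it is unbounded and $c_1$ escapes somewhere on it. On the set where $c_1$ escapes, the B\"ottcher coordinate $\Phi$ of $v_1$ is a proper holomorphic map to $\CC\sm\ov\DD$ \cite{BH}. Its fibers are therefore finite, and $V$ is a curve.

Let $X$ be the normalization of a component of $V$ through $P_{\Theta(\tau)}$. The map $x\mapsto P_x$ is proper and finite-to-one. The wringing deformation of \cite{BH} preserves critical relations and gives a local section of $\Phi$ through every escaping parameter of $X$. So $\Phi$ is a covering map there.

\begin{lemma}\label{sig}
There is a holomorphic section $\sigma$ of $\Phi$ over $S=\{\e^{r+2\pi\ii t}:r>0,\ t\in J\}$ with the following properties at $x=\sigma(\e^{r+2\pi\ii t})$:
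\begin{enumerate}
\item[(i)] $P_x$ is repelling, the rays of $\Theta_1(t)$ crash at $c_1$, and the rays of $\Theta_j$ land at $c_j$ for $j\geq2$.
\item[(ii)] $P_x$ is a limit of visible polynomials with portrait $\Theta(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rays at angles $\tau,\theta_2,\ldots,\theta_{d-1}$ are stable for $P_{\Theta(\tau)}$. Let $y_1,\ldots,y_{d-1}$ be their landing points, as functions of the parameter. On $X$ we have $v_j=y_j$ for $j\geq2$, while $v_1-y_1$ has an isolated zero. By Rouch\'e's theorem, for small $r$ there is a nearby $x$ with $v_1=R_{P_x,\tau}(r)$. The rays of the chords are lifts of the stable rays and stay close to their unperturbed positions. So they crash or land as in (i). Let $\sigma$ be the section of $\Phi$ through this $x$.

On $\sigma(S)$ the rays of the fixed chords and their images are unbroken, since $J$ avoids the orbits of the $\theta_j$. The set where these rays land as in (i) is open by stability. At a limit point of this set, the cycles on which the passive orbits end are not attracting. So no critical point is periodic, and none has an infinite bounded orbit. Hence all cycles are repelling. The periods of the $\theta_j$ are distinct, so the rays at angles $\theta_j$ are again stable. The set is therefore closed as well. The chord crashing at $c_1$ varies continuously, and (i) follows.

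For (ii), work in the full space of marked polynomials near $P_x$, and put $w=\e^{r+2\pi\ii t}$. The system $\Phi=w$, $v_j=y_j$ $(j\geq2)$ has an isolated solution at $P_x$. So the system $\Phi=w$, $v_j=R_{P,\theta_j}(\rho)$ $(j\geq2)$ has solutions tending to $P_x$ as $\rho\to0$. These solutions are visible with portrait $\Theta(t)$.
\end{proof}

\subsection{Impressions in the curve}\label{imp}

For $t\in J$, let $E(t)\subset X$ be the set of limit points of $\sigma(w)$ as $w\to\e^{2\pi\ii t}$. It is a continuum, depends upper semicontinuously on $t$, and projects into $I(\Theta(t))$ by Lemma \ref{sig}(ii).

\begin{proof}[Proof of part (i) of the Sliding Lemma]
Every $x\in E(t)$ is a parameter of $\sC(d)$ and a limit of parameters at which $c_1$ escapes. By Montel's theorem, $x$ is also a limit of distinct parameters at which $c_1$ is preperiodic to a repelling cycle. Only finitely many parameters in $X$ have a passive orbit ending on a superattracting cycle. So $P_x$ is a limit of Misiurewicz polynomials, and $P_x\in\Sigma(d)$.

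The projection of $\bigcup_{t\in J}E(t)$ is connected. By Theorem \ref{kiwi}, its closure is obtained by adding the Misiurewicz polynomials at the two ends of $J$.
\end{proof}

\begin{lemma}\label{block}
Let $\Lambda\subset X$ be a Hausdorff limit of continua $\Lambda_n$ consisting of repelling polynomials. If every member of $\Lambda$ has a non-repelling cycle, then $\Lambda$ is a point.
\end{lemma}

\begin{proof}
Suppose $\Lambda$ is not a point. No member of $\Lambda$ has an attracting cycle, so each has an indifferent one. No cycle is persistently indifferent on $X$, since $X$ contains repelling polynomials. By Baire's theorem there is an open set meeting $\Lambda$ on which the multiplier $\mu$ of some cycle is a coordinate, and in which $\Lambda$ lies on the curve $|\mu|=1$.

Take a small closed disk in this set, centered at a point of $\Lambda$ and not containing $\Lambda$. For large $n$, $\Lambda_n$ has a subcontinuum in the disk which joins a point near the center to the boundary. After passing to a subsequence, these subcontinua converge to a non-degenerate arc of $|\mu|=1$.

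Choose a primitive $q$-th root of unity $\mu_0\neq1$ in the interior of this arc. Only $c_1$ can have an infinite orbit, so at $\mu_0$ the parabolic cycle has one cycle of petals. The cycle that bifurcates from it has multiplier $1-q(\mu^q-1)+o(\mu^q-1)$. Hence every parameter on a short radial segment through $\mu_0$ has a non-repelling cycle. But $\Lambda_n$ must cross this segment for large $n$, a contradiction.
\end{proof}

By Theorem \ref{kiwi}(i) and Lemma \ref{block}, either $E(t)$ is one point with an indifferent cycle, or it consists of repelling polynomials from one class. In the first case put $F(t)=E(t)$. In the second, let $F(t)$ be the connected component containing $E(t)$ of the set of parameters in $X$ that belong to this class. By Theorem \ref{usc}, $F(t)$ is a continuum. It projects into $\hat I(\Theta(t))$.

\begin{lemma}\label{Fusc}
The map $t\mapsto F(t)$ is upper semicontinuous.
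\end{lemma}

\begin{proof}
Let $t_n\to t$ and $F(t_n)\to\Lambda$. Then $\Lambda$ is a continuum which meets $E(t)$. If infinitely many $F(t_n)$ are points, we are done. So assume that each $F(t_n)$ lies in the class of a repelling polynomial.

If $\Lambda$ contains a repelling polynomial, then by Theorem \ref{usc} all of $\Lambda$ is repelling and lies in one class. Hence $\Lambda\subset F(t)$. Otherwise $\Lambda$ is a point by Lemma \ref{block}, and this point lies in $E(t)$.
\end{proof}

Call $s\in J$ {\bit singular} if $F(s)$ is not a point. By Theorem \ref{rigid}, all members of $F(s)$ are then infinitely renormalizable. In particular, $c_1$ is simple and has an infinite orbit on $F(s)$. A singular angle is irrational. Indeed, for rational $t$ the portrait $\Theta(t)$ either is strictly preperiodic or contains a periodic angle, and in both cases $F(t)$ is a point.

\subsection{Bridges}\label{bridge}

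There are countably many types $\omega$ of quadratic puzzles. Let $U_\omega\subset X$ be the set of parameters such that
\begin{enumerate}[leftmargin=*]
\item[$\bullet$] $c_1$ has a quadratic puzzle of type $\omega$;
\item[$\bullet$] the rays at angles $\theta_j$ are stable, and the fixed chords land at the passive critical points.
\end{enumerate}
This set is open, because passive critical values follow their preperiodic points. Let $B_\omega\subset U_\omega$ be the set where the small Julia set is connected, and let $T_\omega$ be the set of angles in (Q2).

\begin{lemma}\label{type}
For every singular angle $s$ there is a type $\omega$ with $s\in T_\omega$ and $F(s)\subset U_\omega$.
\end{lemma}

\begin{proof}
By Theorem \ref{kiwi}(i), at every parameter of $F(s)$ the two rays of each fixed chord land together, hence at a preperiodic critical point. The periods of the $\theta_j$ are distinct. So these are all the passive critical points, no critical orbit contains another critical point, and the rays at angles $\theta_j$ are stable.

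Apply Lemma \ref{expuz} at some $x\in E(s)$. The lamination is constant on $F(s)$ and $c_1$ is never preperiodic there. So the rays of the puzzle are stable at every point of $F(s)$, and no critical orbit crosses them. Since $F(s)$ is connected, it lies in $U_\omega$, where $\omega$ is the type of this puzzle.

The pieces of any fixed depth persist near $x$. For $\sigma(w)$ close to $x$, the critical value $v_1$ lies in the continuation of the same piece as for $x$, and so does the lower part of the ray through $v_1$. Letting $w\to\e^{2\pi\ii s}$, and then letting the depth tend to infinity, we obtain $s\in T_\omega$.
\end{proof}

\begin{lemma}[Bridges]\label{br}
Let $s\in T_\omega$ be singular with $F(s)\subset U_\omega$, and let $W$ be a neighborhood of $F(s)$. If $t,t'\in T_\omega$ are rational and close enough to $s$, then the polynomials $P_{E(t)}$ and $P_{E(t')}$ are joined by a path in $\sC(d)$ which lies in the projection of $W$.
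\end{lemma}

\begin{proof}
We drop the index $\omega$. We may assume that $W$ is connected and has compact closure in $U$. It contains parameters at which $c_1$ escapes, so the lifting property in (Q3) holds. \vs

{\it Step 1. The relevant parameters lie in $B$.} Let $t\in T$ with $E(t)\subset U$. At $\sigma(\e^{r+2\pi\ii t})$, the points $P^{\circ np}(v_1)$ lie on rays with angles in $T$. So they stay in $\ov{A'}$ for a number of returns that tends to infinity as $r\to0$. Thus $E(t)$ meets $B$.

On $F(s)$ the orbit of $v_1$ never meets $\bd A'$, so all of $F(s)$ lies in $B$. The small Julia sets of deep renormalizations avoid the puzzle rays, so $\chi(F(s))$ consists of infinitely renormalizable parameters. It therefore lies in one fiber $Z$ of $\sM$.

If $t\in T$ is rational and close to $s$, then $E(t)$ is a point of $B$. Its straightening is Misiurewicz or has an indifferent cycle. \vs

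{\it Step 2. Short arcs can be lifted.} By (Q2) there are angles $u_n\to s$ in $T$ such that $\pi(u_n)$, and hence $u_n$, is strictly preperiodic. Let $t_n\to s$ be any sequence of rational angles in $T$. It suffices to join $P_{E(t_n)}$ to $P_{E(u_n)}$ for large $n$.

Both $\chi(E(t_n))$ and $\chi(E(u_n))$ accumulate only on $Z$. By \S\ref{man} they are joined by arcs in $\sM$ which also accumulate only on $Z$. Lift these arcs starting at $E(t_n)$. We claim that for large $n$ the lift does not reach $\bd W$.

Otherwise, a Hausdorff limit of the lifts is a continuum $\Lambda\subset B\cap\ov W$ which joins $E(s)$ to $\bd W$ and satisfies $\chi(\Lambda)\subset Z$. On $\Lambda$ the orbit of $c_1$ is infinite. A non-repelling cycle would have to lie in the small filled Julia sets, which contain this orbit, so all cycles are repelling.

It follows that each rational ray at a parameter of $\Lambda$ either is stable or has a forward image landing at a passive critical point. In the second case the rays landing at that critical point continue to land there for nearby parameters in $X$, since the rays landing at its critical value are stable. In both cases the relation of landing together is locally constant on $\Lambda$. So $\Lambda$ lies in one class, and $\Lambda\subset F(s)\subset W$. This is a contradiction. \vs

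{\it Step 3. The lift ends at the right polynomial.} Let $x\in B\cap W$ be the end point of the lift, so $\chi(x)=\chi(E(u_n))$. For $P_{E(u_n)}=P_{\Theta(u_n)}$ the ray at angle $u_n$ lands at $v_1$. By (Q2), the ray at angle $\pi(u_n)$ lands at the critical value of the common straightening. By (Q2) again, $R_{P_x,u_n}$ lands at $v_1$.

Near $E(s)$, the rays crashing at $c_1$ enter the piece $P^{\circ(p-1)}(A')$. As $s$ is irrational, it follows that for $t$ near $s$ the chord $\Theta_1(t)$ consists of the two preimages of $t$ whose rays enter this piece. The piece maps with degree $2$, so for $P_x$ both rays of $\Theta_1(u_n)$ land at $c_1$. The fixed chords land at the passive critical points because $x\in U$. By Theorem \ref{kiwi}(ii), $P_x=P_{\Theta(u_n)}$.
\end{proof}

\subsection{Construction of the path}\label{pfslide}

\begin{proof}[Proof of part (ii) of the Sliding Lemma]
First let $J'\subset J$ be a compact interval with strictly preperiodic end points. By Lemma \ref{Fusc} the sets $\{t:\diam F(t)\geq 1/n\}$ are closed, and the sets $\{t:F(t)\subset U_\omega\}$ are open. So for each $\omega$, the singular angles $s\in J'\cap T_\omega$ with $F(s)\subset U_\omega$ form a countable union of compact sets. By Lemma \ref{type} these sets, over all $\omega$, contain every singular angle of $J'$.

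Enumerate the compact sets. Cover the $m$-th by finitely many intervals of length $<1/m$ given by Lemma \ref{br}, using neighborhoods that project within $\min(\eta,1/m)$ of the projection of $F(s)$. This produces a finite or infinite sequence of closed intervals $N_k$ with rational end points, angles $s_k\in N_k$, sets $T_k$ and numbers $\eta_k\leq\eta$, with the following properties:
\begin{enumerate}[leftmargin=*]
\item[$\bullet$] every singular angle of $J'$ lies in some $T_k\cap N_k$;
\item[$\bullet$] the polynomials belonging to any two rational angles of $T_k\cap N_k$ are joined by a path in $\sC(d)$ within $\eta_k$ of the projection of $F(s_k)$;
\item[$\bullet$] $\eta_k\to0$ and $\diam N_k\to0$ if the sequence is infinite.
\end{enumerate}

We now remove open intervals from $J'$ in stages. Before stage $k$, what remains is a finite union of closed intervals with rational end points. In each of them, consider the irrational points of $T_k\cap N_k$. If there are any, let $t$ and $t'$ be their infimum and supremum. These belong to $T_k\cap N_k$. They are rational, since irrational points of $T_k$ are approached from both sides by others. Remove $]t,t'[$, and define $\gamma$ on $[t,t']$ to be a path from $P_{E(t)}$ to $P_{E(t')}$ as in the second property.

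Every singular angle is eventually removed. For an angle $t$ that is never removed, $F(t)$ is a point and we put $\gamma(t)=P_{F(t)}$.

The map $\gamma$ is clearly continuous on the removed intervals. Let $t$ be an angle that is never removed, and let $t_n\to t$. Passing to subsequences, we have three cases.
\begin{enumerate}[leftmargin=*]
\item[$\bullet$] No $t_n$ is ever removed. Then $\gamma(t_n)\to\gamma(t)$ by Lemma \ref{Fusc}.
\item[$\bullet$] All $t_n$ lie in one removed interval. Then $t$ is one of its end points, and $\gamma(t_n)\to\gamma(t)$ by construction.
\item[$\bullet$] $t_n$ is removed at stage $k_n\to\infty$. Then $s_{k_n}\to t$ and $\eta_{k_n}\to0$, so Lemma \ref{Fusc} applies again.
\end{enumerate}
Thus $\gamma$ is a path, and it lies within $\eta$ of $\bigcup_{t\in J'}\hat I(\Theta(t))$.

Finally, write $J$ as a union of consecutive intervals such as $J'$, and let $\eta$ tend to $0$ toward the two ends of $J$. The portraits at these ends are strictly preperiodic. By Corollary \ref{shrink}, the concatenated path converges to the corresponding Misiurewicz polynomials.
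\end{proof}

\section{Proof of Theorems \ref{A} and \ref{C}}\label{pfAC}

Call a generic portrait a {\bit vertex} if its values are strictly preperiodic and have pairwise distinct periods. Vertices are dense among generic portraits.

\begin{lemma}\label{chain}
Any two vertices in a connected open set $\sU$ of generic portraits are joined by a finite chain of slides in $\sU$.
\end{lemma}

\begin{proof}
It suffices to show that every $\Theta\in\sU$ has a neighborhood in which any two vertices can be so joined. Choose $3(d-1)$ cycles of $m_d$ with distinct periods, none containing a value of $\Theta$. Then choose a box $J_1\times\cdots\times J_{d-1}\subset\sU$ around $\Theta$, in the value coordinates, such that each $J_i$ avoids all these cycles.

Given two vertices in the box, select $d-1$ of the cycles, say $O_1,\ldots,O_{d-1}$, whose periods occur in neither vertex. A strictly preperiodic value lies on no cycle, so a sufficiently short motion of it to another strictly preperiodic value is a slide. By $d-1$ such slides, each of the two vertices can be moved to one whose $i$-th value is an iterated preimage of $O_i$ for every $i$. The two new vertices are joined by changing one coordinate at a time. Each of these changes is a slide, because the $J_i$ avoid all the $O_j$.
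\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $P$ be repelling and rigid. By Theorem \ref{kiwi}(iii) there is a portrait $\Theta$ with $I(\Theta)=\{P\}$. Take the path from $\Theta$ to $\Theta^*$ given by Lemma \ref{hub}. Applying Lemma \ref{chain} in shrinking neighborhoods of consecutive segments of this path, we obtain a bi-infinite chain of slides. Their portraits converge to $\Theta$ at one end and to $\Theta^*$ at the other.

Realize each slide by a path as in part (ii) of the Sliding Lemma, with $\eta\to0$ at both ends. By Corollary \ref{shrink}, the concatenation converges to $P$ at one end and to $P_{\Theta^*}$ at the other. So all rigid repelling polynomials lie in the path component of $P_{\Theta^*}$.

One of them is the Chebyshev polynomial $C_d$, defined by $C_d(z+1/z)=z^d+z^{-d}$, which is Misiurewicz. For $0<\rho\leq1$, the monic centered polynomial $\rho^dC_d(z/\rho)$ maps $[-2\rho,2\rho]$ into itself and has all its critical points in this interval. So it belongs to $\sC(d)$. As $\rho\to0$ it tends to $z^d$.
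\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $P$ be Misiurewicz. Use the same chain of slides, but realize each slide by a continuum as in part (i) of the Sliding Lemma. The closure of their union is a continuum in $\Sigma(d)$ containing $P$ and $P_{\Theta^*}$. So all Misiurewicz polynomials lie in one connected component of $\Sigma(d)$. They are dense in $\Sigma(d)$, which is therefore connected.

By \cite{DF}, almost every polynomial for the bifurcation measure satisfies the topological Collet--Eckmann condition and is repelling. Such a polynomial is at most finitely renormalizable. The second assertion now follows from Theorems \ref{rigid} and \ref{A}.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{pfB}

Say that $P\in\sC(d)$ has {\bit rank} $k$ if it has exactly $k$ attracting cycles, none superattracting, and exactly $k$ critical points with infinite orbits, counted with multiplicity. Each attracting cycle then attracts exactly one of these critical points. Polynomials of rank $0$ are Misiurewicz. In view of Theorem \ref{A}, it suffices to prove the following two lemmas.

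\begin{lemma}
Every hyperbolic component of $\sC(d)$ contains a polynomial of some rank $k$.
\end{lemma}

\begin{proof}
By \cite{M3}, the component is parametrized by the Blaschke products fixing $0$ which model the maps between consecutive critical Fatou components. All products of the correct degrees occur, up to normalization.

On a non-periodic component take $z\mapsto z^m$. In each cycle of components, take for one of the maps
$$
z\mapsto z\left(\frac{z+a}{1+\bar az}\right)^{m-1},\qquad 0<|a|<1 .
$$
Apart from one simple critical point, all critical points of this map are sent to $0$. Going backward around the cycle, take each remaining map to be a unicritical product fixing $0$ whose critical value is a non-zero preimage of $0$ under the next map. The return map has non-zero multiplier, so the one remaining critical point has an infinite orbit. All the others are strictly preperiodic.
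\end{proof}

\begin{lemma}
Every polynomial of rank $k\geq1$ is joined by a path in $\sC(d)$ to one of rank $k-1$.
\end{lemma}

\begin{proof}
Single out one attracting cycle, with multiplier $\mu$, and let $c$ be the critical point with infinite orbit that it attracts. Mark the critical points and the attracting cycles. Keep the relations satisfied by the $d-1-k$ finite critical orbits, and fix the multipliers of the other $k-1$ attracting cycles. This defines an algebraic set of dimension at least $1$. Let $X$ be the normalization of a component through our polynomial.

Wherever $0<|\mu|<1$, the $k$ attracting cycles must attract all $k$ remaining critical points, so the polynomial lies in $\sC(d)$. Since $\sC(d)$ is compact, $X$ is a curve. Also, the component $H$ of $\{|\mu|<1\}$ containing our polynomial is relatively compact, and $\mu$ maps it properly onto $\DD$. All but finitely many points of $\bd H$ have $\mu$ as a local coordinate. These points can be reached by paths in $H$ that avoid $\mu=0$. \vs

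{\it Step 1. Increasing the period.} Move to such a boundary point at which $\mu$ is a primitive $q$-th root of unity, $q\geq2$, and cross it radially. As in the proof of Lemma \ref{block}, we reach a polynomial of rank $k$ in which the chosen cycle has been replaced by an attracting cycle with $q$ times the period. No finite critical orbit ends on the new cycle.

Repeat this once more, now with $q$ very large. During the second move, the finite critical orbits in the Julia set end on cycles that remain repelling. The periods of the rays landing on these cycles stay the same, so the number of such rays is bounded independently of $q$. A repelling point with $N$ rays lies on the boundaries of at most $N$ Fatou components. So for large $q$ these cycles avoid the boundaries of the components $\Delta_1,\ldots,\Delta_p$ of the immediate basin of the new attracting cycle. Consequently $c$ is the only critical point in $\bigcup\ov{\Delta_i}$. \vs

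{\it Step 2. A quadratic puzzle.} The polynomial is now subhyperbolic. Each critical point other than $c$, and each $\Delta_j$ with $j\neq i$, is separated from $\Delta_i$ by two rational rays landing together on $\bd\Delta_i$. The forward images of these rays land on $\bigcup\bd\Delta_i$, so they are stable. They define a quadratic puzzle for $c$ of period $p$.

Define $\mu$, $X$ and $H$ using the new cycle. Move through $H$ to a point $x\in\bd H$ at which $\mu$ has irrational argument. Along the way there are no parabolic cycles, the finite critical orbits end on other cycles, and the remaining critical orbits are infinite. So the rays stay stable, and the puzzle persists up to and including $x$. \vs

{\it Step 3. Leaving through a small limb.} The straightening $\chi(x)$ lies on the boundary of a hyperbolic component of $\sM$, at an irrational internal angle. By the Yoccoz inequality \cite{H}, the limbs attached near $\chi(x)$ have diameters tending to $0$. By Theorem \ref{veins}, each contains an arc from its root to a Misiurewicz parameter. Hence there are arbitrarily short paths in $\sM$ from $\chi(x)$ to Misiurewicz parameters.

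The map $\chi$ is not constant, since $\mu$ varies. By (Q3), a sufficiently short such path lifts to a short path starting at $x$. Along the lift, the orbit of $c$ stays in the small filled Julia sets, the finite critical orbits stay finite, and the other $k-1$ cycles keep attracting their critical points. So the lift lies in $\sC(d)$. At its end $c$ is preperiodic to a repelling cycle, and the rank is $k-1$.
\end{proof}

\end{document}
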